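\documentclass[11pt,leqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\newtheorem{rec}[thm]{Recollection}
\newtheorem{cons}[thm]{Construction}
\newtheorem{convention}[thm]{Convention}
\newtheorem{remark}[thm]{Remark}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
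\newcommand{\Abar}{\overline{\mathcal{A}}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\fp}{\mathrm{fp}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator*{\colim}{colim}

\title{A chromatic Nullstellensatz for $\mathbb{E}_3$-rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every $\bE_3$-ring with nonzero $K(n)$-homology admits an $\bE_1$-ring map to a Morava K-theory of height $n$ over an algebraically closed field. This holds at all primes and all finite heights. The multiplication on Morava K-theory may be prescribed in advance, and the resulting homology theory satisfies a K\"unneth formula. We deduce nilpotence and thick subcategory theorems for all $L_n$-local $\bE_3$-rings. The commutativity hypothesis is optimal: we construct an $\bE_2$-ring that has nonzero $K(n)$-homology for every $n$ and maps to no Morava K-theory of positive height.
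\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Every nonzero commutative ring maps to an algebraically closed field. We prove the corresponding statement for ring spectra that have only an $\bE_3$-multiplication, with Morava K-theories in the role of fields.

Our starting point is the work of Angelini-Knoll, Hahn and Wilson on the algebraic K-theory of Morava K-theory~\cite{AKHW24}, which has been continued in~\cite{AKB26}. At the end of their paper they ask whether Morava K-theories, or rings like them, are algebras over a large class of $\bE_2$-rings~\cite[\S~4.5]{AKHW24}. The interest of the question is that a computation for one ring gives information about every ring that maps to it. Here we determine how much commutativity guarantees such a map.

\subsection{Three questions about points}

Fix a prime $p$. By a point of a ring spectrum we mean an $\bE_1$-ring map to a Morava K-theory.

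\begin{quest}[Existence of points]\label{quest:existence}
If $K(n)\otimes R\neq 0$, does $R$ have a point of height $n$?
\end{quest}

For $\bE_\infty$-rings the answer is yes. Mathew constructed residue fields for rational Noetherian $\bE_\infty$-rings~\cite{Mat17}. The chromatic Nullstellensatz of Burklund, Schlank and Yuan gives an $\bE_\infty$-map from any nonzero $T(n)$-local $\bE_\infty$-ring to a Lubin--Tate theory~\cite{BSY22}, and this is the main step in their proof of redshift for $\bE_\infty$-rings.

For finite $m$, the conclusion of~\cite{BSY22} is false for $\bE_m$-rings. Burklund has shown that suitable Moore spectra are $\bE_m$-rings~\cite{Bur22}, and a ring in which $p$ is nilpotent cannot map to a Lubin--Tate theory. The proof in~\cite{BSY22} does not adapt either. It kills classes one after another, and tensor products in $\bE_m$-rings lose commutativity at each step. We know of no earlier answer to Question~\ref{quest:existence} for the class of $\bE_m$-rings at a positive height, for any finite $m\geq 2$.

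\begin{quest}[Enough points]\label{quest:enough}
Do the points of $R$ detect nilpotence, and do they classify the thick subcategories of perfect $R$-modules?
\end{quest}

The model for this question is the work of Devinatz, Hopkins and Smith on the sphere~\cite{DHS88,HS98}. Balmer proved an abstract nilpotence theorem in which Morava K-theories are replaced by homological residue fields~\cite{Bal20,BKS19}. These are abelian categories, and in general they need not resemble vector spaces. The recent examples of~\cite{Cou26,Ram26} show how far general rigid tensor categories can be from the categories of perfect modules met in practice.

\begin{quest}[Commutativity]\label{quest:sharp}
What is the least $m$ for which Question~\ref{quest:existence} has a positive answer for all $\bE_m$-rings?
\end{quest}

\subsection{Detailed results}

We first fix the targets of our maps.

\begin{convention}\label{conv:E}
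For $n\geq 1$ and an algebraically closed field $k$ of characteristic $p$, let $E(k)$ be the Lubin--Tate $\bE_\infty$-ring of the Honda formal group of height $n$ over $k$~\cite{GH04}. We write
\[
\pi_*E(k)=W(k)[[u_1,\dots,u_{n-1}]][\beta^{\pm1}],\qquad u_0=p,\qquad \fm=(u_0,\dots,u_{n-1}),
\]
where $|\beta|=2$. For $n=0$, we take $k$ algebraically closed of characteristic zero, $E(k)=k[\beta^{\pm1}]$ and $\fm=0$.
\end{convention}

\begin{defin}\label{def:point}
A \emph{Morava K-theory of height $n$ over $k$} is an $\bE_1$-$E(k)$-algebra $K$ with $\pi_*K=\pi_*E(k)/\fm$. For an algebraically closed extension $k'$ of $k$, we put $K_{k'}=K\otimes_{E(k)}E(k')$.

Let $R$ be an $\bE_3$-ring and let $\phi\colon R\to K$ be a map of $\bE_1$-rings. For a map $f$ of perfect $R$-modules, let $\rk_\phi(f)$ be the rank of $\pi_*(K\otimes_Rf)$ over $\pi_*K$. We call $\phi$ a \emph{K\"unneth point} if
\[
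\rk_\phi(f\otimes_R g)=\rk_\phi(f)\cdot\rk_\phi(g)
\]
for all such maps $f$ and $g$.
\end{defin}

Our three main results answer Questions~\ref{quest:existence}--\ref{quest:sharp}.

\begin{thmx}[Nullstellensatz]\label{thm:A}
Let $0\leq n<\infty$, and let $K$ be any Morava K-theory of height $n$ over $k$. If $R$ is an $\bE_3$-ring with $K(n)\otimes R\neq0$, then there are an algebraically closed extension $k'$ of $k$ and a K\"unneth point
\[
R\longrightarrow K_{k'}.
\]
\end{thmx}

\begin{thmx}[Nilpotence and thick subcategories]\label{thm:B}
Let $R$ be an $L_n$-local $\bE_3$-ring, and consider its K\"unneth points $\phi\colon R\to K$ of height at most $n$.
\begin{enumerate}
\item A map $f$ of perfect $R$-modules is $\otimes$-nilpotent if and only if $\rk_\phi(f)=0$ for every $\phi$.
\item A perfect module $X$ lies in the thick subcategory generated by a perfect module $Y$ if and only if $K\otimes_RY=0$ implies $K\otimes_RX=0$ for every $\phi$.
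\end{enumerate}
\end{thmx}

\begin{thmx}[Sharpness]\label{thm:C}
For each prime $p$ there is an $\bE_2$-ring $R$ such that $K(n)\otimes R\neq0$ for all $n$, and $R$ admits no $\bE_1$-ring map to a Morava K-theory of positive height at $p$.
\end{thmx}

Theorems~\ref{thm:A} and~\ref{thm:B} have no finiteness, connectivity or evenness hypotheses. The ring in Theorem~\ref{thm:C} is a localization of the topological Hochschild cohomology of $\bS[x]/x^p$. For algebraic K-theory we obtain the following.

\begin{cor}\label{cor:K}
In the situation of Theorem~\ref{thm:A}, there is a unit-preserving map of spectra $\K(R)\to\K(K_{k'})$ which on $\pi_0$ is a ring homomorphism $\K_0(R)\to\bZ$. In particular $\bZ$ is a retract of the ring $\K_0(R)$.
\end{cor}

\begin{remark}
A point makes $K_{k'}$ a ring under $R$. This is weaker than the $R$-algebra structure asked about in~\cite{AKHW24}, and it is what is needed to compare units in localizing invariants. In this form their question has a positive answer for all $\bE_3$-rings. By Theorem~\ref{thm:C}, even this form fails for the class of all $\bE_2$-rings.
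\end{remark}

\begin{remark}
Finite height is essential. Over the $\bE_\infty$-ring $\bF_p^{tC_p}$, the regular representation of $C_p$ gives an acyclic complex with $p$ cells of dimension zero. So the unit has finite order in $\K_0(\bF_p^{tC_p})$, and this ring maps to no ring whose homotopy is an evenly graded field.
\end{remark}

\subsection{The method}

We start with a homological residue field of $R\otimes E(k)$, in the sense of Balmer, Krause and Stevenson~\cite{BKS19}. The main task is to show that the graded endomorphism ring $\Lambda$ of its unit is a field. The elements of $\Lambda$ are not homotopy classes, so we cannot simply attach cells along them.

To get around this, we build an associative $R$-algebra $F$ that behaves like a quasi-free algebra in the sense of Cuntz and Quillen~\cite{CQ95}, as far as the residue field can see. Every element of $\Lambda$ then lifts to a homotopy class in the center of $F$. The center is an $\bE_2$-ring, so no commutativity has to be carried through an induction. This is the main new idea of the paper. It was suggested by Burklund's use of Adams filtration to remove obstructions to multiplicative structure~\cite{Bur22}.

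Once a class is central we can kill it. For odd classes we adapt the last step of the proof of the nilpotence theorem~\cite[\S~3]{DHS88}. For even classes we use the obstruction class of Strickland~\cite{Str99}. The same center shows that the Bocksteins of $u_0,\dots,u_{n-1}$ stay independent in the residue field. This last fact turns the residue field into a rank one module over Morava K-theory.

\section{Central classes}\label{sec:central}

In this section we collect three facts about $\bE_2$-algebras over Lubin--Tate theory. We show how to kill central classes of odd degree in Section~\ref{sec:odd}, and of even degree in Section~\ref{sec:even}. In Section~\ref{sec:coefficients} we show that no element of $\fm\setminus\fm^2$ can be killed together with $\fm^2$.

\begin{convention}
We write $E=E(k)$ and fix a Morava K-theory $K$ over $k$. The spectrum $E$ is $p$-local, $\pi_*E$ is torsion-free, and $E\otimes\bF_p=0$. For $v\in\pi_0E$, let $Cv$ be the cofiber of $v\colon E\to E$. The unit of $K$ extends over each $Cu_i$, and multiplying these extensions gives an equivalence of $E$-modules
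\[
Cu_0\otimes_E\cdots\otimes_ECu_{n-1}\simeq K.
\]

In Sections~\ref{sec:central} and~\ref{sec:residue}, $R$ is an $\bE_3$-$E$-algebra. The $\infty$-category $\Mod_R$ is $\bE_2$-monoidal. Tensor products of $R$-modules are taken over $R$, and an \emph{algebra} is an $\bE_1$-algebra in $\Mod_R$.
\end{convention}

\begin{defin}
For an algebra $F$, let $\cD_F$ be the monoidal $\infty$-category of $F$-bimodules in $\Mod_R$. The \emph{center} of $F$ is the $\bE_2$-$E$-algebra $Z(F)=\End_{\cD_F}(F)$. We write $\bar z\in\pi_*F$ for the image of $z\in\pi_*Z(F)$. For a left $F$-module $M$, the map of $R$-modules underlying $z\otimes_FM$ is left multiplication by $\bar z$.
\end{defin}

All three facts rest on the following well-known consequence of the Hopkins--Mahowald theorem.

\begin{lem}\label{lem:HM}
Let $Z$ be an $\bE_2$-$E$-algebra. If $x\in\pi_*Z$ satisfies $px=0$, then $x$ is nilpotent. In particular, if $p=0$ in $\pi_0Z$, then $Z=0$.
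\end{lem}

\begin{proof}
The localization $Z[x^{-1}]$ is an $\bE_2$-ring in which $p=0$, and the free such ring is $\bF_p$; see~\cite[\S~4 and Appendix~A]{MNN15}. So $Z[x^{-1}]$ is a retract of $\bF_p\otimes Z[x^{-1}]$. The latter is a module over $\bF_p\otimes E=0$.
\end{proof}

\subsection{Classes of odd degree}\label{sec:odd}

Let $JS^{2l}\simeq\Omega S^{2l+1}$ be the James construction, with its filtration by the subcomplexes $J_j=J_jS^{2l}$. The arguments of this subsection follow~\cite[\S~3]{DHS88}.

\begin{lem}\label{lem:james}
Let $l\geq2$, and let $\cL$ be a local system of $E$-modules on $JS^{2l}$ with fiber $G$. Each of the following conditions implies that $G=0$.
\begin{enumerate}
\item The map $G\to\colim_{J_1}\cL$ is null.
\item The $E$-module $\colim_{J_{p-1}}\cL$ is zero.
\end{enumerate}
\end{lem}

\begin{proof}
Let $U$ be the $p$-localization of the $\bE_2$-ring $\Sigma^\infty_+\Omega^2S^{2l+1}$. The local system makes $G$ a left $E\otimes U$-module.

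For (1), note that $\colim_{J_1}\cL$ is the cofiber of the action on $G$ of the bottom class $c\in\pi_{2l-1}U$. The hypothesis makes $c$ surjective on $\pi_*G$. On the other hand $2c^2=0$. So $c$ is nilpotent in $\pi_*(E\otimes U)$, by Lemma~\ref{lem:HM} if $p=2$ and trivially otherwise. Hence $G=0$.

For (2), let $\cJ_j$ be the $p$-local suspension spectrum of the fiber of $J_j\to JS^{2l}$, with a disjoint base point. It is a right $U$-module with one free cell in each of the dimensions $0,2l,\dots,2lj$, and $\cJ_j\otimes_UG=\colim_{J_j}\cL$. Cap product with the projection $\Sigma^\infty JS^{2l}\to S^{2l}$ from the James splitting defines a map of $U$-modules
\[
\cJ_{p-1}/\cJ_0\longrightarrow\Sigma^{2l}\cJ_{p-1}.
\]
For dimension reasons it factors through $\Sigma^{2l}\cJ_{p-2}$. After applying $-\otimes_U\bZ_{(p)}$, it becomes the map $x^j\mapsto jx^{j-1}$ on $H_*(JS^{2l};\bZ_{(p)})=\bZ_{(p)}[x]$, in the range $1\leq j\leq p-1$. So it gives an equivalence $\cJ_{p-1}/\cJ_0\simeq\Sigma^{2l}\cJ_{p-2}$. We therefore have two cofiber sequences
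\[
\Sigma^{2l(p-1)-1}U\to\cJ_{p-2}\to\cJ_{p-1},\qquad \Sigma^{2l-1}\cJ_{p-2}\to U\to\cJ_{p-1}.
\]
By hypothesis, the first map in each becomes an equivalence after applying $-\otimes_UG$. Composing them gives a class $b\in\pi_{2lp-2}U$ that acts invertibly on $G$.

Now use the Snaith splitting~\cite{Sna74} and the homology of $\Omega^2S^{2l+1}$~\cite[Part~III]{CLM76}. They show that $U$ is the sum of $\bS_{(p)}$, of $S^{2l-1}_{(p)}$, of $\Sigma^{2lp-2}\bS/p$, and of a $(2lp-2)$-connected spectrum. The first two components of $b$ lie in positive stems, so they vanish after tensoring with $E$. The third is killed by $p$. By Lemma~\ref{lem:HM}, $b$ is nilpotent in $\pi_*(E\otimes U)$. Hence $G=0$.
\end{proof}

\begin{rec}\label{rec:james-hopf}
For $q$ a power of $p$, the James--Hopf map $H_q\colon JS^{2m}\to JS^{2mq}$ has $p$-local fiber $J_{q-1}S^{2m}$. More generally, the pullback of $J_jS^{2mq}$ along $H_q$ is $p$-locally $J_{(j+1)q-1}S^{2m}$. See~\cite{Tod56} and~\cite[\S~3]{DHS88}.
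\end{rec}

\begin{prop}\label{prop:odd}
Let $F$ be a nonzero algebra, and let $c\in\pi_*Z(F)$ have odd degree. Then there is a map of algebras $F\to F'$ that sends $\bar c$ to zero, with $F'\neq0$.
\end{prop}

\begin{proof}
After multiplying by a power of $\beta$, we may assume that $|c|=2m-1$ with $m\geq2$. Then $c$ defines a pointed map $S^{2m}\to B\Aut_{\cD_F}(F)$. This extends to a monoidal functor $\cL\colon JS^{2m}\to\cD_F$. Its colimit $F'$ is an algebra under $F$; see~\cite{AB19}. Put $T_r=\colim_{J_r}\cL$. Then $T_0=F$, and $T_1$ is the cofiber of $c$. So $\bar c$ maps to zero in $F'$.

Suppose that $F'=0$. Then the unit is zero in $\pi_0T_r$ for some $r$. The multiplication maps $T_r\otimes T_s\to T_{r+s}$ show that $T_s\to T_{r+s}$ is a null map of $E$-modules for every $s$.

Regard $\cL$ as a local system of $E$-modules. For $q$ a power of $p$, let $\cL_q$ be its left Kan extension along $H_q$. By Recollection~\ref{rec:james-hopf}, the fiber of $\cL_q$ is $T_{q-1}$, and its colimit over $J_j$ is $T_{(j+1)q-1}$. If $q\geq r$, then $T_{q-1}\to T_{2q-1}$ is null, so $T_{q-1}=0$ by Lemma~\ref{lem:james}(1). By Lemma~\ref{lem:james}(2), $T_{pq-1}=0$ implies $T_{q-1}=0$ for every power $q$ of $p$. Descending induction gives $F=T_0=0$, a contradiction.
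\end{proof}

\subsection{Classes of even degree}\label{sec:even}

An even class need not act as zero on its own cofiber. The obstruction is a class of odd degree (cf.~\cite[\S~3]{Str99}), which we can now remove.

\begin{prop}\label{prop:even}
Let $F$ be a nonzero algebra, and let $z\in\pi_0Z(F)$. Then there are a nonzero algebra $F'$ under $F$ and a left $F$-module $M$ with the following properties.
\begin{enumerate}
\item As an $R$-module, $M$ is the cofiber of left multiplication by $\bar z$ on $F'$.
\item Left multiplication by $\bar z$ on $M$ is a null map of $R$-modules.
\end{enumerate}
\end{prop}

\begin{proof}
Let $V$ be the free $\bE_2$-ring on a class $t$ of degree zero, so that $\pi_0V=\bZ[t]$. Form the cofiber sequence of $V$-modules
\[
V\xrightarrow{\ t\ }V\xrightarrow{\ i\ }C\xrightarrow{\ q\ }\Sigma V.
\]
The map $t\otimes_V C$ is null on the bottom cell, so it equals $\gamma\circ q$ for some $\gamma\in\pi_1C$. The class $q\gamma\in\pi_0V$ is killed by $t$, so it is zero. Hence $t\otimes_V C=i\circ c\circ q$ for some $c\in\pi_1V$.

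The class $z$ determines an exact monoidal functor $\Mod_V\to\cD_F$. We keep the names $C$ and $c$ for their images. Apply Proposition~\ref{prop:odd} to $c$ to obtain $F'$, and put $M=C\otimes_FF'$. Then (1) is clear. The map $z\otimes_FM$ factors through $c\otimes_FF'$. This is left multiplication on $F'$ by the image of $\bar c$, which is zero.
\end{proof}

\subsection{The Lubin--Tate parameters}\label{sec:coefficients}

\begin{prop}\label{prop:coefficients}
Let $n\geq1$, and let $Z$ be an $\bE_2$-$E$-algebra with $K\otimes_EZ\neq0$. If the kernel of $\pi_0E\to\pi_0Z$ contains $\fm^2$, then it equals $\fm^2$.
\end{prop}

\begin{proof}
Otherwise the kernel contains an element $v=\sum_{i\leq j}c_iu_i$, where $c_i\in W(k)$ and $c_j$ is a unit. By Lemma~\ref{lem:HM}, we have $j\geq1$. We will move $v$ by an automorphism of $E$ and reduce to the case $j=0$.

Take the universal deformation $G$ to be $p$-typical, with
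\[
[p]_G(x)=px+_Gu_1x^p+_G\cdots+_Gu_{n-1}x^{p^{n-1}}+_Gx^{p^n}\equiv\sum_{i<n}u_ix^{p^i}\mod(\fm^2,x^{p^n}).
\]
The formal sum of the identity and the $j$-th power of Frobenius is an automorphism $\gamma$ of the Honda formal group, with $\gamma(x)\equiv x+x^{p^j}$ modulo $x^{p^j+1}$. It determines an $\bE_\infty$-automorphism $g$ of $E$, which is $W(k)$-linear on $\pi_0$, and an isomorphism $\tilde\gamma\colon G\to g_*G$ lifting $\gamma$. Reducing the identity $\tilde\gamma([p]_G(x))=[p]_{g_*G}(\tilde\gamma(x))$ gives
\[
\sum_{i\leq j}u_ix^{p^i}\equiv px^{p^j}+\sum_{i\leq j}g(u_i)x^{p^i}\mod(\fm^2,x^{p^j+1}).
\]
So modulo $\fm^2$ we have $g(u_i)\equiv u_i$ for $i<j$, and $g(u_j)\equiv u_j-p$. Hence $v-g(v)\equiv c_jp$.

Let $g_*Z$ be the base change of $Z$ along $g$, and put $Z'=Z\otimes_Eg_*Z$. The elements $v$ and $g(v)$ and the ideal $\fm^2$ all vanish in $\pi_0Z'$. So $p=0$ there, and $Z'=0$ by Lemma~\ref{lem:HM}. But $K\otimes_Eg_*Z\neq0$ because $g$ preserves $\fm$, and $K\otimes_EZ$ is a nonzero sum of shifts of $K$. So $K\otimes_EZ'\neq0$, a contradiction.
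\end{proof}

\section{Homological residue fields}\label{sec:residue}

The goal of this section is to determine the structure of the homological residue fields of $R$. We recall their construction in Section~\ref{sec:setup}. In Section~\ref{sec:quasifree} we build the algebra whose center realizes the endomorphisms of the unit, and in Section~\ref{sec:field} we show that these endomorphisms form a field. We enlarge the ground field in Section~\ref{sec:rational}, and treat the Bocksteins in Section~\ref{sec:bockstein}.

\subsection{Setup}\label{sec:setup}

\begin{rec}\label{rec:freyd}
The following facts hold for any $\bE_3$-ring $R$. They can be found in~\cite{Kra97}, \cite[\S~2]{BKS19} and~\cite[Appendix~A]{BKS20}. The last two references treat symmetric monoidal categories. The constructions use the symmetry only to identify left with right, for which a braiding suffices.
\begin{enumerate}
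\item Let $\cA$ be the category of additive presheaves of abelian groups on the homotopy category of perfect $R$-modules. It is a locally coherent Grothendieck category, braided monoidal under Day convolution. The restricted Yoneda functor $y\colon\Mod_R\to\cA$ is homological and braided monoidal, and it preserves filtered colimits. Every object $y(M)$ is flat. The finitely presented objects form an abelian subcategory $\cA^{\fp}$, and they are the images of the maps $y(f)$, for $f$ a map of perfect modules.
\item An \emph{ideal} is a Serre subcategory $\cB\subset\cA^{\fp}$ closed under tensoring with $y(X)$ for all perfect $X$. Let $\Abar$ be the quotient of $\cA$ by the localizing subcategory that $\cB$ generates. It is locally coherent and braided monoidal, and its category of finitely presented objects is $\cA^{\fp}/\cB$. The composite
\[
h\colon\Mod_R\to\cA\to\Abar
\]
is again homological and braided monoidal, preserves filtered colimits, and takes flat values.
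\item A map of $\bE_3$-rings induces an exact, monoidal, colimit-preserving functor on the categories $\cA$, compatible with $y$.
\end{enumerate}
\end{rec}

\begin{defin}
A \emph{residue ideal} is a maximal proper ideal. Every proper ideal is contained in one, by Zorn's lemma. For an $R$-module $M$, put
\[
\Ann(M)=\{A\in\cA^{\fp}: A\otimes y(M)=0\}.
\]
This is an ideal because $y(M)$ is flat, and it is proper when $M\neq0$. It contains $\im y(f)$ exactly when $y(f\otimes M)=0$.
\end{defin}

\begin{convention}
For the rest of this section we fix a residue ideal $\cB$ of the $\bE_3$-$E$-algebra $R$. We write $\Sigma^d\one=h(\Sigma^dR)$ and
\[
\Lambda_d=\Hom_{\Abar}(\Sigma^d\one,\one).
\]
An element $a$ of the graded commutative ring $\Lambda$ acts naturally on each object $A$ of $\Abar$, by $a\otimes A$. A map $f$ of $R$-modules is \emph{$h$-null} if $h(f)=0$. For an $E$-module $P$, we abbreviate $h(R\otimes_EP)$ to $hP$.
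\end{convention}

\begin{lem}\label{lem:basic}
\leavevmode
\begin{enumerate}
\item Suppose that $hM\neq0$, and let $a\in\Lambda$ be homogeneous. If $a\otimes hM$ is zero, then $a$ is zero. If $a\otimes hM$ is invertible, then $a$ is invertible.
\item Let $X$ and $X'$ be perfect, and let $a\colon hX\to hX'$ be a map in $\Abar$. Then there are maps of perfect modules $s\colon Y\to X$ and $f\colon Y\to X'$ such that $h(s)$ is an epimorphism and $h(f)=a\circ h(s)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $hM$ is flat, the objects $A\in\cA^{\fp}$ with $A\otimes hM=0$ in $\Abar$ form a proper ideal containing $\cB$. This ideal must be $\cB$. Applying this to the image, kernel and cokernel of $a$ proves (1).

For (2), represent $a$ by a map $A\to y(X')/A'$, where $A\subset y(X)$ is finitely presented and both $y(X)/A$ and $A'$ lie in $\cB$. Choose an epimorphism $y(Y)\to A$, which defines $s$. Since $y(Y)$ is projective, the map $y(Y)\to y(X')/A'$ lifts to $y(X')$, which defines $f$.
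\end{proof}

\subsection{An algebra with a large center}\label{sec:quasifree}

\begin{defin}
An $R$-module $M$ is \emph{local} if every $h$-null map from a perfect module to $M$ is null.
\end{defin}

\begin{cons}\label{cons:F}
Put $F_0=R$. Given an algebra $F_i$, let $W_i\to F_i$ be the sum of a set of representatives for all $h$-null maps from perfect modules to $F_i$. Let $F_{i+1}$ be the algebra obtained from $F_i$ by freely adding a nullhomotopy of $W_i\to F_i$. In other words, $F_{i+1}$ is the pushout of algebras $F_i\leftarrow T(W_i)\to R$, where $T$ denotes the free algebra and the right-hand map is zero on $W_i$. We put $F=\colim_iF_i$, and write $\eta\colon R\to F$ for the unit.
\end{cons}

\begin{lem}\label{lem:local}
The algebra $F$ is nonzero, and every left or right $F$-module $M$ is local. Consequently $\cB\subset\Ann(M)$, and $hM\neq0$ whenever $M\neq0$.
\end{lem}

\begin{proof}
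Embed $\one$ in an injective object $I$ of $\Abar$. By Brown representability there is an $R$-module $N\neq0$ with $[-,N]\cong\Hom(h(-),I)$. Every $h$-null map to $N$ is null. By adjunction, the same holds for the internal endomorphism algebra $\underline{\End}(N)$. So a map of algebras $F_i\to\underline{\End}(N)$ always extends over $F_{i+1}$. Hence $F$ acts on $N$, and $F\neq0$.

Let $W$ be perfect. Since $hW$ is finitely presented, an $h$-null map $W\to F$ factors through an $h$-null map $W\to F_i$. It is null in $F_{i+1}$, so $F$ is local. By duality, $X\otimes F$ is local for every perfect $X$.

Now let $M$ be a right $F$-module; left modules are treated in the same way. An $h$-null map $W\to M$ factors through an $h$-null map $W\to X$ with $X$ perfect. It is then the composite $W\to X\otimes F\to M\otimes F\to M$, whose first map is null. So $M$ is local.

If $f\colon X\to X'$ is an $h$-null map of perfect modules, then $f\otimes M$ is an $h$-null map to a local module. So $y(f\otimes M)=0$, which shows that $\cB\subset\Ann(M)$. If $hM=0$, then all maps from perfect modules to $M$ are null, so $M=0$.
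\end{proof}

\begin{lem}\label{lem:realize}
Let $X$ be perfect. For each map $a\colon hX\to\one$ there is a unique homotopy class $\alpha\colon X\to F$ with $h(\alpha)=h(\eta)\circ a$.
\end{lem}

\begin{proof}
Uniqueness holds because $F$ is local. Choose $s\colon Y\to X$ and $f\colon Y\to R$ as in Lemma~\ref{lem:basic}(2). The restriction of $\eta f$ to the fiber of $s$ is $h$-null, hence null. So $\eta f=\alpha s$ for some $\alpha$. Since $h(s)$ is an epimorphism, $h(\alpha)=h(\eta)\circ a$.
\end{proof}

In particular we obtain a ring homomorphism $\Lambda\to\pi_*F$, $a\mapsto\alpha$. For any left $F$-module $M$, left multiplication by $\alpha$ induces the map $a\otimes hM$.

Let $\Omega\in\cD_F$ be the fiber of the multiplication $\mu\colon F\otimes F\to F$. The next lemma is the sense in which $F$ is quasi-free.

\begin{lem}\label{lem:quasifree}
Every $h$-null map of bimodules $\psi\colon\Omega\to M$ is null.
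\end{lem}

\begin{proof}
The bimodule $\Omega$ is the cotangent complex of the associative algebra $F$~\cite[Theorem~7.3.5.1]{Lur17}. So $\psi$ corresponds to a derivation, that is, to a section $F\to F\oplus M$ of the trivial square-zero extension. Its underlying map $\delta\colon F\to M$ factors through $\psi$, and so is $h$-null.

We trivialize the derivation on each $F_i$ in turn. Suppose that a trivialization on $F_i$ has been chosen. By the universal property of $F_{i+1}$, the obstruction to extending it is a map of $R$-modules $o\colon\Sigma W_i\to M$. Let $X_i$ be the cofiber of $W_i\to F_i$. The composite $X_i\to\Sigma W_i\xrightarrow{o}M$ is the restriction of $\delta$ along $X_i\to F_{i+1}$, so it is $h$-null. The map $hX_i\to h\Sigma W_i$ is an epimorphism, because $W_i\to F_i$ is $h$-null. So $o$ is $h$-null. Since $W_i$ is a sum of perfect modules and $M$ is local, $o$ is null. The resulting compatible trivializations give one on $F$.
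\end{proof}

\begin{prop}\label{prop:center}
\leavevmode
\begin{enumerate}
\item For every $a\in\Lambda_d$, the class $\alpha\in\pi_dF$ lifts to $\pi_dZ(F)$.
\item Let $v\in\pi_0E$. If $\one\to hCv$ has a retraction in $\Abar$, then $v=0$ in $\pi_0Z(F)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E\to P\to\bar P$ be a cofiber sequence of perfect $E$-modules, and let $r\colon hP\to\one$ be a retraction of $\one\to hP$. Lemma~\ref{lem:realize} gives a map $e\colon R\otimes_EP\to F$ that extends $\eta$ and induces $h(\eta)\circ r$. We claim that $e$ extends to a map of bimodules $P\otimes_EF\to F$ that restricts to the identity of $F$.

The map $e$ induces a map of bimodules
\[
e'\colon P\otimes_E(F\otimes F)\simeq F\otimes(R\otimes_EP)\otimes F\longrightarrow F
\]
extending $\mu$. The braiding of $\Abar$ is natural with respect to $r$, so
\[
h(e')=r\otimes h(\mu).
\]
Let $Q$ be the pushout of $P\otimes_E(F\otimes F)\leftarrow F\otimes F\to F$. Then $e'$ and $\id_F$ define a map $Q\to F$. The fiber of $Q\to P\otimes_EF$ is $\bar P\otimes_E\Omega$, so the obstruction to our claim is a map of bimodules $\psi\colon\bar P\otimes_E\Omega\to F$.

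Up to sign, the composite of $\psi$ with $P\otimes_E\Omega\to\bar P\otimes_E\Omega$ is the restriction of $e'$. This restriction is $h$-null by the displayed formula. Since $hP\to h\bar P$ is an epimorphism, $\psi$ is $h$-null. Its adjoint $\Omega\to\bar P^\vee\otimes_EF$ is then null by Lemma~\ref{lem:quasifree}. This proves the claim.

For (1), take $P=E\oplus\Sigma^dE$ and $r=(1,a)$. For (2), take $P=Cv$. Then $F\to Cv\otimes_EF$ has a retraction in $\cD_F$, so $v\cdot\id_F$ is null.
\end{proof}

\subsection{The endomorphisms of the unit}\label{sec:field}

\begin{thm}\label{thm:field}
The ring $\Lambda$ vanishes in odd degrees, and $\Lambda_0$ is a field. The object $\one$ is simple. For every perfect module $X$, the object $hX$ has finite length, and each of its composition factors is $\one$ or $\Sigma\one$.
\end{thm}

\begin{proof}
Let $a\in\Lambda$ have odd degree. By Propositions~\ref{prop:center}(1) and~\ref{prop:odd}, there is a nonzero algebra $F'$ under $F$ in which $\alpha=0$. Then $a\otimes hF'=0$, while $hF'\neq0$ by Lemma~\ref{lem:local}. So $a=0$ by Lemma~\ref{lem:basic}(1).

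Let $a\in\Lambda_0$ be a nonunit. Lift $\alpha$ to $z\in\pi_0Z(F)$, and take $F'$ and $M$ as in Proposition~\ref{prop:even}. By Lemma~\ref{lem:basic}(1), the map $a\otimes hF'$ is not invertible, so $hM\neq0$. Since $a\otimes hM=0$, the same lemma gives $a=0$.

It follows that every nonzero map $\Sigma^i\one\to\Sigma^j\one$ is invertible. Call an object of $\Abar$ \emph{unipotent} if it has a finite filtration with quotients of the form $\Sigma^i\one$. Consider a nonzero map from $\Sigma^i\one$ to a unipotent object, and the first stage of the filtration through which it factors. The map is an isomorphism onto the top quotient of that stage. So it is a monomorphism with unipotent cokernel. By induction on the number of cells, $hX$ is unipotent for every finite cell module $X$.

Dually, a nonzero map from a unipotent object to $\one$ is an epimorphism. The objects $hX$, for $X$ a finite cell module, generate $\Abar$. So $\one$ is simple. The last statement follows, since perfect modules are retracts of finite cell modules and $\Sigma^2\one\cong\one$.
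\end{proof}

We say that $\cB$ has \emph{height $n$} if $\fm$ maps to zero in $\Lambda_0$. In that case $\Lambda_0$ is a field extension of $k$, and $\one\to hK$ is a monomorphism.

\subsection{Enlarging the ground field}\label{sec:rational}

Let $k'$ be an algebraically closed extension of $k$, and put $R_{k'}=R\otimes_EE(k')$. We say that a residue ideal $\cB'$ of $R_{k'}$ \emph{extends} $\cB$ if it contains the image of $\cB$. Base change then induces an exact monoidal functor $\Abar\to\Abar{}'$ and a ring map $\Lambda\to\Lambda'$. By maximality, $\cB$ is the preimage of $\cB'$.

\begin{lem}\label{lem:extension}
Suppose that $\cB$ has height $n$. Let $a\in\Lambda_0$ and $c\in k'$ be such that $a\otimes1-1\otimes c$ is not invertible in $\Lambda_0\otimes_kk'$. Then $\cB$ extends to a residue ideal of $R_{k'}$ for which $a=c$ in $\Lambda_0'$. In particular, taking $a=c=0$, extensions always exist.
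\end{lem}

\begin{proof}
Put $F_{k'}=F\otimes_EE(k')$, and lift $c$ to $\tilde c\in\pi_0E(k')$. By Proposition~\ref{prop:center}(1), there is $z\in\pi_0Z(F_{k'})$ with $\bar z=\alpha-\tilde c$. Let $M$ be the cofiber of $z$ in $F_{k'}$-bimodules. Left multiplication by $\bar z^2$ is null on $M$.

We claim that $M\neq0$. The object $hF$ embeds in $h(F\otimes_EK)$, so $\pi_*(F\otimes_EK)$ is a nonzero vector space over $\Lambda_0$. Hence
\[
\pi_*(F_{k'}\otimes_EK)=\pi_*(F\otimes_EK)\otimes_kk'
\]
is a nonzero free module over $\Lambda_0\otimes_kk'$. The class $\bar z$ acts on it by $a\otimes1-1\otimes c$, which is not invertible. This proves the claim.

Choose a residue ideal $\cB'$ containing $\Ann(M)$. The module $M$ is a retract of $F_{k'}\otimes M$, and $\cB\subset\Ann(F)$, so $\cB'$ extends $\cB$. Represent $a$ by maps $s,f\colon Y\to R$ as in Lemma~\ref{lem:basic}(2), so that $\eta f=\alpha s$. Over $R_{k'}$, put $f'=f-\tilde cs$. Then $f'\otimes M$ is $s\otimes M$ followed by left multiplication by $\bar z$. Hence $f'\otimes f'\otimes M$ is null, and $f'\otimes f'$ is $h$-null for $\cB'$. This says that $(a-c)^2=0$ in $\Lambda_0'$. By Theorem~\ref{thm:field}, $a=c$.
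\end{proof}

\begin{prop}\label{prop:rational}
Suppose that $\cB$ has height $n$. Then for some algebraically closed extension $k'$ of $k$, there is a residue ideal of $R_{k'}$ that extends $\cB$ and has $\Lambda_0'=k'$.
\end{prop}

\begin{proof}
We build a well-ordered chain of algebraically closed fields with residue ideals, each extending the earlier ones. There are two kinds of step.

At a successor stage we may choose any element $a$ of the current field $\Lambda_0$. We pass to an algebraic closure of $\Lambda_0$ and apply Lemma~\ref{lem:extension} with $c=a$. After this step the image of $a$ lies in the ground field.

At a limit stage we take the union of the fields. The ideals generated by the images of the earlier residue ideals form a chain, and each is proper by Lemma~\ref{lem:extension}. We choose a residue ideal containing their union.

A \emph{round} is a well-ordered sequence of steps that treats every element of the field $\Lambda_0$ present at its start. Perform $\omega_1$ rounds, followed by a final limit step, and call the result $(k',\cB')$. The functor $E(-)$ preserves $\omega_1$-filtered colimits, so $R_{k'}$ is the colimit of the earlier rings.

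Let $a\in\Lambda_0'$ be represented by a pair $(s,f)$. This pair is defined at an earlier stage. A pair represents an element of $\Lambda_0$ exactly when two maps are $h$-null: the map to the cofiber of $s$, and the restriction of $f$ to the fiber of $s$. These conditions hold at the earlier stage, because its residue ideal is the preimage of $\cB'$. So $a$ comes from that stage, and the next round puts it in the ground field.
\end{proof}

\subsection{Independence of the Bocksteins}\label{sec:bockstein}

\begin{prop}\label{prop:socle}
Suppose that $\cB$ has height $n$ and that $\Lambda_0=k$. Then the unit $\one\subset hK$ is the only simple subobject of $hK$.
\end{prop}

\begin{proof}
There is nothing to prove if $n=0$. For $v\in\fm$, the sequence $0\to\one\to hCv\to\Sigma\one\to0$ is exact. Its class defines a $\pi_0E$-linear map
\[
\fm\longrightarrow\Ext^1_{\Abar}(\Sigma\one,\one),\qquad v\longmapsto[v],
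\]
which vanishes on $\fm^2$. By Proposition~\ref{prop:center}(2), every element of its kernel vanishes in $\pi_0Z(F)$. We have $K\otimes_EZ(F)\neq0$, since $F$ is a $Z(F)$-module with $K\otimes_EF\neq0$. So the kernel is $\fm^2$, by Proposition~\ref{prop:coefficients}. In other words, $[u_0],\dots,[u_{n-1}]$ are linearly independent over $k=\Lambda_0$.

Give $hK=\bigotimes_ihCu_i$ the tensor product of the filtrations $\one\subset hCu_i$. Its $s$-th quotient is a sum of copies of $\Sigma^s\one$, indexed by the subsets $S\subset\{0,\dots,n-1\}$ of size $s$. Let $x\colon\Sigma^d\one\to hK$ be nonzero, and let $s$ be the first stage through which it factors. We must show that $s=0$.

Suppose that $s\geq1$. Choose $S$ for which the component $x_S$ in the $s$-th quotient is nonzero, and choose $T\subset S$ of size $s-1$. Project $hCu_i$ to $\Sigma\one$ for each $i\in T$. Up to a shift, this carries $x$ into stage one of the filtration of $\bigotimes_{i\notin T}hCu_i$. That stage is the extension of $\bigoplus_{i\notin T}\Sigma\one$ by $\one$ classified by the $[u_i]$. The existence of the lift gives a relation
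\[
\sum_{i\notin T}\pm\, x_{T\cup\{i\}}[u_i]=0,
\]
whose coefficients lie in $k$ after multiplication by a power of $\beta$. One coefficient is $x_S$, which contradicts independence.
\end{proof}

\section{Points, nilpotence and thick subcategories}\label{sec:points}

We now turn residue fields into points. We prove Theorem~\ref{thm:A} in Section~\ref{sec:existence}, and Theorem~\ref{thm:B} in Section~\ref{sec:nilpotence}.

\subsection{Existence of points}\label{sec:existence}

\begin{prop}\label{prop:point}
Let $R$ be an $\bE_3$-$E$-algebra with a residue ideal of height $n$ such that $\Lambda_0=k$. Then there is a K\"unneth point $\phi\colon R\to K$, which is a map of $\bE_1$-$E$-algebras. For every map $f$ of perfect modules, $\rk_\phi(f)$ is the length of $\im h(f)$.
\end{prop}

\begin{proof}
The object $hK$ is an algebra in $\Abar$, and its right modules form a Grothendieck category. A nonzero submodule of $hK$ contains a simple subobject, so it contains the unit by Proposition~\ref{prop:socle}. Thus $hK$ is a simple right module. Let $I$ be its injective hull.

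Consider the functor $M\mapsto\Hom_{hK}(hM,I)$ on right modules over the algebra $R\otimes_EK$ in $\Mod_R$, that is, on left modules over the ring $R\otimes_EK^{\op}$. It is cohomological and takes sums to products. So it is represented by a module $N$. A map from a simple module to $I$ lands in $hK$. Using Proposition~\ref{prop:socle} again, we find
\[
\pi_dN=\Hom_{hK}(\Sigma^dhK,I)=\Hom_{hK}(\Sigma^dhK,hK)=\Hom_{\Abar}(\Sigma^d\one,hK)=\Lambda_d.
\]
Since $\Lambda=k[\beta^{\pm1}]$, the right $K$-module $N$ is free of rank one. The action of $R$ is therefore a map of $\bE_1$-$E$-algebras
\[
\phi\colon R\longrightarrow\End_K(N)\simeq K.
\]

For a perfect $R$-module $X$, there are natural isomorphisms
\[
\Hom_k(\pi_0(K\otimes_RX),k)\cong[X,N]_R\cong\Hom_{\Abar}(hX,I).
\]
The functor $\Hom_{\Abar}(-,I)$ is exact, because $hK$ is flat. It sends $\one$ to $k$ and $\Sigma\one$ to zero. By Theorem~\ref{thm:field}, the rank of $\pi_d(K\otimes_Rf)$ is thus the multiplicity of $\Sigma^d\one$ in $\im h(f)$. Adding the cases $d=0$ and $d=1$ gives the formula for $\rk_\phi(f)$.

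Finally, tensoring an object of finite length with another is exact. To see this, note that $\Sigma^i\one$ is flat and that flat objects are closed under extensions. So $\im h(f\otimes g)\cong\im h(f)\otimes\im h(g)$. Its composition factors are the tensor products of those of $\im h(f)$ with those of $\im h(g)$. Hence $\phi$ is a K\"unneth point.
\end{proof}

\begin{thm}\label{thm:main}
Let $K$ be a Morava K-theory of height $n$ over $k$. Let $R$ be an $\bE_3$-ring, and let $M$ be an $R$-module with $K(n)\otimes M\neq0$. Then there are an algebraically closed extension $k'$ of $k$ and a K\"unneth point $\phi\colon R\to K_{k'}$ such that $\rk_\phi(f)=0$ whenever $\im y(f)\in\Ann(M)$.
\end{thm}

\begin{proof}
The spectra $K$ and $K(n)$ have the same Bousfield class. So $M\otimes_{\bS}K$ is a nonzero module over the $\bE_3$-$E$-algebra $R\otimes_{\bS}E$. Choose a residue ideal $\cB$ containing its annihilator. Then $\cB$ contains the image of $\Ann(M)$. Each $u_i^2$ acts as zero on $K$, so $u_i^2=0$ in $\Lambda_0$. By Theorem~\ref{thm:field}, $\cB$ has height $n$.

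Extend $\cB$ as in Proposition~\ref{prop:rational}, and apply Proposition~\ref{prop:point} over $k'$. Composing the resulting point with $R\to R\otimes_{\bS}E(k')$ gives $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A} and Corollary~\ref{cor:K}]
Take $M=R$ in Theorem~\ref{thm:main}. The induced map $\K_0(R)\to\K_0(K_{k'})=\bZ$ sends $X$ to the multiplicity of $\one$ in $hX$ minus that of $\Sigma\one$. This is multiplicative, by the last paragraph of the proof of Proposition~\ref{prop:point}.
\end{proof}

\subsection{Nilpotence}\label{sec:nilpotence}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
For (1), the K\"unneth formula shows that a $\otimes$-nilpotent map has rank zero. For the converse, replace $f$ by its adjoint $g\colon R\to X$. Each of $f$ and $g$ factors through the other tensored with a perfect module. So this replacement affects neither nilpotence nor the vanishing of the rank at a K\"unneth point.

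Suppose that $g$ is not $\otimes$-nilpotent. Then the colimit $M$ of the maps $g\otimes X^{\otimes j}\colon X^{\otimes j}\to X^{\otimes(j+1)}$ is nonzero. It is $L_n$-local, since it is an $R$-module and $L_n$ is smashing. So $K(i)\otimes M\neq0$ for some $i\leq n$.

Let $w\colon W\to R$ be the fiber of $g$, and put $A=\im y(w)=\ker y(g)$. The map $A\otimes y(g)$ is zero, because its composite with the monomorphism $A\otimes y(X)\to y(X)$ is zero. So $A\in\Ann(M)$. Theorem~\ref{thm:main} gives a K\"unneth point of height $i$ with $\rk_\phi(w)=0$. By exactness, $\rk_\phi(g)=1$.

For (2), the condition is clearly necessary. For sufficiency we use the argument of Hopkins and Smith~\cite{HS98}. Let $w\colon W\to R$ be the fiber of the coevaluation $g\colon R\to Y\otimes Y^\vee$. If $K\otimes_RY\neq0$, then $\rk_\phi(g)=1$, because $g\otimes Y$ is split injective. In that case $\rk_\phi(w)=0$. If $K\otimes_RY=0$, then $K\otimes_RX=0$ by hypothesis. So $w\otimes X$ has rank zero at every K\"unneth point.

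By (1), $w^{\otimes j}\otimes X^{\otimes j}$ is null for some $j$. Hence $X^{\otimes j}$ is a retract of the cofiber of this map, which lies in the thick ideal generated by $Y$. That ideal contains $X$, since $X$ is a retract of $X\otimes X^\vee\otimes X$. Every thick subcategory of perfect modules is an ideal, so this completes the proof.
\end{proof}

\section{An $\bE_2$-ring without points}\label{sec:example}

In this section we prove Theorem~\ref{thm:C}. The example comes from the fact that in characteristic $p$, the free bimodule over a truncated polynomial algebra of height $p$ is a $p$-fold extension of the diagonal bimodule. We construct the ring in Section~\ref{sec:ring}, and rule out its points in Section~\ref{sec:nopoints}.

\subsection{The ring}\label{sec:ring}

Let $A=\bS[x]/x^p$ be the spherical monoid ring of the pointed monoid $\{0,1,x,\dots,x^{p-1}\}$, graded by giving $x$ weight one. All bimodules in this section are graded, and $M(w)$ denotes $M$ with its weights raised by $w$. Put $A^e=A\otimes A^{\op}$ and $\xi=x\otimes1-1\otimes x$. The endomorphisms of the unit in graded $A$-bimodules form a graded $\bE_2$-ring. We denote its underlying $\bE_2$-ring by
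\[
H=\bigoplus_{w\in\bZ}\map_{A^e}(A,A(w)).
\]

\begin{lem}\label{lem:chi}
Let $Q$ be the cofiber of $\xi\colon A^e(1)\to A^e$. There is a cofiber sequence of graded bimodules
\[
Q\longrightarrow A\xrightarrow{\ \chi\ }\Sigma^2A(p).
\]
\end{lem}

\begin{proof}
We have $Q\simeq A\otimes_{\bS[x]}A$. Let $Q'$ be the fiber of the multiplication $Q\to A$, and put $L=\Sigma^{-1}Q'(-p)$. As a left module, $Q\simeq A\oplus\Sigma A(p)$. So $L$ is a free left $A$-module on a class $e$ of degree and weight zero. By the Hurewicz theorem, $\pi_0L\cong H_1(Q;\bZ)$, on which $\xi$ acts as zero. So $e$ defines a map of bimodules $Q\to L$.

The bimodule $Q'$ is built from free cells of weight at least $p$, and $L$ vanishes in those weights. So the map is null on $Q'$, and it factors through a map $A\to L$. This last map sends $1$ to $e$, so it is an equivalence.
\end{proof}

Lemma~\ref{lem:chi} gives $A$ a bimodule cell structure with finitely many cells below each weight. Since $A$ is bounded in weight, for any $\bE_1$-ring $D$ we have an equivalence of rings
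\begin{equation}\label{eq:basechange}
H\otimes D\simeq\bigoplus_w\map_{A^e\otimes D}(A\otimes D,A(w)\otimes D).
\end{equation}

\begin{defin}
Let $R=H[\chi^{-1}]$. This is an $\bE_2$-ring; see~\cite[Appendix~A]{MNN15}.
\end{defin}

\begin{lem}\label{lem:nonzero}
We have $K(n)\otimes R\neq0$ for all $n$.
\end{lem}

\begin{proof}
The graded spectrum $\bS\otimes_{A^e}Q$ lies in weights $0$ and $1$. So $\bS\otimes_{A^e}\chi$ is an equivalence in weights at least $p$. It follows that $\bS\otimes_{A^e}\chi^j$ is an equivalence in weight $jp$, where its target is $S^{2j}$. By~\eqref{eq:basechange}, $\chi^j$ is nonzero in $\pi_*(H\otimes K(n))$ for every $j$.
\end{proof}

\subsection{The absence of points}\label{sec:nopoints}

Let $K$ be a Morava K-theory of positive height over $k$. Put $A_K=A\otimes K^{\op}$ and $P=A^e\otimes K^{\op}$, and regard both as graded left $P$-modules.

\begin{lem}\label{lem:filtration}
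The module $P$ has a finite filtration with quotients $A_K(j)$, for $0\leq j\leq p-1$.
\end{lem}

\begin{proof}
Write $x$ for $x\otimes1$. Since $\pi_0K$ has characteristic $p$, we have $(x-\xi)^p=x^p-\xi^p$, and so
\[
\pi_*P=k[\beta^{\pm1}][x,\xi]/(x^p,\xi^p),\qquad\pi_*A_K=\pi_*P/\xi.
\]
We construct modules $M_j$ with $\pi_*M_j\cong\xi^j\pi_*P$, starting from $M_0=P$.

Suppose that $M_j$ is given, with $j<p$. The module $\pi_*M_j$ has a free resolution whose terms are generated in the weights $j,p,p+j,2p,\dots$, or a shorter one if $j=0$. The module $\pi_*A_K(j)$ vanishes in weights at least $p+j$. So the weight-preserving groups $\Ext^s_{\pi_*P}(\pi_*M_j,\pi_*A_K(j))$ vanish for $s\geq2$. By the universal coefficient spectral sequence, the surjection $\pi_*M_j\to\pi_*A_K(j)$ is induced by a map of modules. Let $M_{j+1}$ be its fiber. The process ends with $M_p=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
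By Lemma~\ref{lem:nonzero}, it remains to rule out a map of $\bE_1$-rings $\phi\colon H\to K$ that sends $\chi$ to a unit. Such a map makes $K$ a left module over the $E(k)$-algebra $H\otimes K^{\op}$.

Let $\cE$ be the smallest stable subcategory of graded $P$-modules that contains all $A_K(w)$. Using~\eqref{eq:basechange}, define an exact functor from $\cE$ to $E(k)$-modules by
\[
\omega(M)=\Bigl(\bigoplus_w\map_P(A_K,M(w))\Bigr)\otimes_{H\otimes K^{\op}}K.
\]
It sends each $A_K(w)$ to $K$. So the groups $\pi_0\omega(M)$ and $\pi_1\omega(M)$ have finite length over $\pi_0E(k)$, and the difference of their lengths is additive in cofiber sequences. By Lemma~\ref{lem:filtration}, $P$ lies in $\cE$, and for $M=P$ this difference is $p$. In particular $\omega(P)\neq0$.

Now consider the natural transformation $\chi\otimes_AM\colon M\to\Sigma^2M(p)$. For $M=A_K(w)$, the functor $\omega$ carries it to multiplication by the unit $\phi(\chi)$. So $\omega$ carries it to an equivalence for every $M$ in $\cE$. For $M=P$ it is null, because $P$ is free on a class of weight zero and $P(p)$ vanishes in weight zero. Hence $\omega(P)=0$, a contradiction.
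\end{proof}

\end{document}
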